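\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\tef}{transcendental entire function}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Multipliers of entire functions]{Fast escaping continua and the multipliers of entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{30D05, 37F10}

\begin{abstract}
It is known that every non-real number field contains all the multipliers of some transcendental entire function. We settle the remaining case, that of real fields and of $\Q$ in particular, by showing that no transcendental entire function has only real multipliers. In fact every complex number of large modulus is, with small relative error, the multiplier of a repelling cycle. We also show that the moduli of the multipliers are never all integers, and that a conjugacy of Julia sets which preserves multipliers is affine. Finally, we show that a transcendental entire function is never conformally conjugate to a rational map near a homoclinic orbit. None of these results needs a hypothesis on growth or on singular values.
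\end{abstract}

\maketitle

\section{Introduction}

Throughout, $f$ denotes a {\tef}, $f^n$ its $n$th iterate and $J(f)$ its Julia set; see \cite{wB93} for the basic theory. The {\it multiplier} of a periodic point~$z$ of least period~$n$ is the number $(f^n)'(z)$, and~$z$ is {\it repelling} if this number has modulus greater than~1. By a theorem of Baker \cite{iB68}, the repelling periodic points are dense in $J(f)$.

Milnor \cite{jM06} asked which rational maps have only integer multipliers. The following facts are now known.
\begin{itemize}
\item A rational map whose multipliers are all integers of one imaginary quadratic field is a power map, a Chebyshev map or a Latt\`es map \cite{JX23}. The same conclusion holds if the multipliers all lie in one number field \cite{vH23}, or if their moduli are all integers \cite{JXZ}.
\item A rational map whose multipliers are all real is a Latt\`es map or has its Julia set in a circle \cite{EvS}.
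\item No {\tef} has all its multipliers in the ring of integers of an imaginary quadratic field \cite{BGHR}.
\end{itemize}
The result on number fields does not carry over to entire functions. Buff, Gorbovickis and Huguin \cite{BGH} proved that if $K\subset\C$ is a number field {\it not contained in} $\R$, then there are {\tef}s all of whose multipliers lie in~$K$. Their theorem leaves open whether the multipliers of such a function can all be rational, or all be real. Our first result shows that they cannot.

\begin{theorem}\label{dense}
Let~$f$ be a {\tef}, let~$V$ be an open set that meets $J(f)$ and let $\eps>0$. Then, for every $\mu\in\C$ of sufficiently large modulus, $f$ has a repelling periodic point in~$V$ whose multiplier $\mu'$ satisfies
\[
|\mu'/\mu-1|<\eps .
\]
\end{theorem}

Together with \cite{BGH}, this gives a complete answer for number fields.

\begin{corollary}\label{fields}
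A number field $K\subset\C$ contains all the multipliers of some {\tef} if and only if $K\not\subset\R$.
\end{corollary}

Theorem~\ref{dense} concerns relative errors, so it does not prevent the moduli of the multipliers from being integers. Our next result does.

\begin{theorem}\label{integer}
Let~$f$ be a {\tef} and let~$V$ be an open set that meets $J(f)$. Then~$f$ has a repelling periodic point in~$V$ whose multiplier has non-integer modulus.
\end{theorem}

The same methods show that the multipliers determine the function, once the cycles have been matched by a topological conjugacy. A related rigidity theorem, for tame functions and locally bi-Lipschitz conjugacies, is due to Skorulski and Urba\'nski \cite{SU}.

\begin{theorem}\label{marked}
Let~$f$ and $\wt f$ be {\tef}s and let $\psi:J(f)\to J(\wt f)$ be a homeomorphism with $\psi\circ f=\wt f\circ\psi$. Suppose that $z$ and $\psi(z)$ have the same multiplier whenever~$z$ is a repelling periodic point of~$f$. Then $\psi$ is the restriction of a complex affine map.
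\end{theorem}

Next we ask whether a {\tef} can contain a conformal copy of part of a rational dynamical system. Inou \cite{hI11} showed that two rational or entire maps with conformally conjugate polynomial-like restrictions are both factors of a third map; see also \cite{BE07}. As far as we know, it has not been decided whether one of the two maps can be rational and the other transcendental. We rule this out using only one orbit.

By a {\it homoclinic set} of a rational map~$Q$ at a repelling fixed point~$q$ we mean a set $\{q_k:k\ge 0\}\ne\{q\}$ such that
\[
q_0=q,\quad Q(q_{k+1})=q_k\;\text{ for } k\ge0,\quad\text{and}\quad q_k\to q .
\]

\begin{theorem}\label{copy}
Let~$f$ be a {\tef} and let~$\Lambda$ be a homoclinic set of a rational map~$Q$ at~$q$. If $\varphi$ is holomorphic near~$\Lambda$ and $\varphi\circ Q=f\circ\varphi$ near~$\Lambda$, then $\varphi$ is constant near~$q$.
\end{theorem}

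Every polynomial-like map of degree at least~2 has an iterate with a homoclinic set in its Julia set. So we have the following corollary.

\begin{corollary}\label{polylike}
No polynomial-like restriction, of degree at least~2, of an iterate of a {\tef} is conformally conjugate to a restriction of a rational map.
\end{corollary}

{\it Remarks}\; 1. The homoclinic set in Theorem~\ref{copy} cannot be replaced by the point~$q$ alone, since repelling fixed points are linearisable.

2. For results on the size of the multipliers of a given period, see \cite{BL18}. Our theorems do not prescribe the period.

\medskip
We use two devices that also appear in the work of Rippon and Stallard \cite{RS17}, who refined Eremenko's construction \cite{aE89} of escaping points. They pull sets back through several adjacent Wiman--Valiron quadrilaterals, and they exploit the fact that the core $A_R(f)$ of the fast escaping set is closed and has only unbounded components. We apply both devices, not to~$f$, but to functions that linearise~$f$. The first shows that the Julia set, seen in a linearising coordinate, occupies infinitely many directions. The second shows that~$f$ is not a factor of a polynomial of degree at least~2.

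To pass from these facts to multipliers we study cycles that shadow a homoclinic orbit. This method is due to Eremenko and van Strien \cite{EvS}, and was developed further in \cite{JX23} and \cite{BGHR}. For hyperbolic rational maps, the distribution of the arguments of multipliers was determined in \cite{OW}.

Section~\ref{pullback} contains the two pullback arguments, and Section~\ref{homoclinic} applies them to Poincar\'e functions. Theorems~\ref{dense} and~\ref{integer} are proved in Section~\ref{proofs1}, and Theorems~\ref{marked} and~\ref{copy} in Section~\ref{proofs2}. We end with some questions in Section~\ref{questions}.

\section{Pulling back the Julia set and the fast escaping set}\label{pullback}

We write $M(r,f)=\max_{|z|=r}|f(z)|$. We need the following consequence of Wiman--Valiron theory; see \cite{wH74} or \cite[Theorems~2.1 and~2.2]{RS17}.

\begin{lemma}\label{WV}
Let $\Phi$ be a {\tef} and, for $r>0$, choose $z(r)$ with $|z(r)|=r$ and $|\Phi(z(r))|=M(r,\Phi)$. Then there is a function $N(r)\to\infty$ such that
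\[
\Phi\bigl(z(r)e^{t/N(r)}\bigr)=\Phi(z(r))\,e^{t}\,(1+o(1)),
\]
uniformly for $|t|\le 10$, as $r\to\infty$ outside a set of finite logarithmic measure.
\end{lemma}

Thus a small disc about $z(r)$ contains adjacent quadrilaterals, each of which covers the circle $\{w:|w|=M(r,\Phi)\}$. We pull back a point of $J(f)$ through two of them.

\begin{lemma}\label{lines}
Let~$f$ and $\Phi$ be {\tef}s. Then $\Phi^{-1}(J(f))$ is not contained in a finite union of lines through~$0$.
\end{lemma}

\begin{proof}
Suppose that it is contained in such a union. Then $\Phi$ maps each of the finitely many complementary sectors into a Fatou component of~$f$.

If~$f$ has a multiply connected Fatou component, then all its Fatou components are bounded \cite[Theorem~3.1]{iB84}. In this case $\Phi$ is bounded, which is impossible. Hence all the Fatou components are simply connected, and so $J(f)$ meets every sufficiently large circle centred at~$0$.

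For large~$r$ outside the exceptional set in Lemma~\ref{WV}, we can therefore choose $\theta\in[-\pi,\pi]$ with $w=\Phi(z(r))e^{i\theta}\in J(f)$. By Lemma~\ref{WV} and Rouch\'e's theorem, the equation $\Phi(z(r)e^{t/N(r)})=w$ has solutions
\[
t=i\theta+o(1)\quad\text{and}\quad t=i\theta+2\pi i+o(1).
\]
These give two points of $\Phi^{-1}(J(f))$ whose arguments differ by $(2\pi+o(1))/N(r)$. This quantity is positive and tends to~$0$, which is impossible for points on finitely many fixed lines through~$0$.
\end{proof}

Now let $M^n$ denote the $n$th iterate of $r\mapsto M(r,f)$. For~$R$ so large that $M(r,f)>r$ when $r\ge R$, put
\[
A_R(f)=\{z:|f^n(z)|\ge M^n(R)\;\text{ for all } n\ge 0\}.
\]
This set is closed and non-empty, and all its components are unbounded \cite[Theorem~1.1]{RS12}.

\begin{theorem}\label{nofactor}
Let~$f$ be a {\tef}, let $d\ge2$ be an integer and let $\rho\ge1$. Suppose that~$H$ is holomorphic in $\{w:|w|>\rho\}$ and that
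\begin{equation}\label{Heq}
H(w^d)=f(H(w)),\quad\text{for } |w|>\rho.
\end{equation}
Then $H(w)$ is bounded as $w\to\infty$.
\end{theorem}

\begin{proof}
Suppose not. If~$H$ had a pole at $\infty$, then the left side of \eqref{Heq} would have a pole there and the right side an essential singularity. So~$H$ has an essential singularity at $\infty$.

Fix $\rho_1>\rho$, take~$R$ so large that $A_R(f)$ is defined and $R>\max_{|w|=\rho_1}|H(w)|$, and put
\[
Y=\{w:|w|\ge\rho_1,\;H(w)\in A_R(f)\}.
\]
Then~$Y$ is closed and does not meet the circle $\{w:|w|=\rho_1\}$. By Picard's theorem, $Y$ contains a point~$w_0$.

We first show that~$Y$ meets every circle $\{w:|w|=r\}$ with $r>|w_0|$. If it misses one of them, put $W=\{w:\rho_1<|w|<r\}$. Then $H(W)$ is a bounded open set that meets $A_R(f)$. Its boundary lies in $H(\partial W)$, so does not meet $A_R(f)$. Hence $A_R(f)$ has a bounded component, which is false.

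Next, let $w\in Y$ and suppose that $\omega^{d^n}=1$. By \eqref{Heq}, the point $z=H(\omega w)$ satisfies
\[
|f^k(z)|=|f^k(H(w))|\ge M^k(R),\quad\text{for } k\ge n.
\]
The inequality $|f^k(z)|\ge M^k(R)$ then holds for $k<n$ too, because $|f^k(z)|<M^k(R)$ implies that $|f^{k+1}(z)|<M^{k+1}(R)$. Thus $\omega w\in Y$.

These roots of unity $\omega$ are dense in the unit circle and~$Y$ is closed, so~$Y$ is a union of circles centred at~$0$. It follows that~$Y$ contains $\{w:|w|>|w_0|\}$. Hence $|H|\ge R$ near $\infty$, contrary to the Casorati--Weierstrass theorem.
\end{proof}

\begin{corollary}\label{nofactor2}
Let~$f$ be a {\tef}, let~$X$ be $\C$ or $\C^*=\C\setminus\{0\}$, and let $g:X\to X$ be a rational map of degree at least~$2$. Then every holomorphic function $\varphi:X\to\C$ with $\varphi\circ g=f\circ\varphi$ is constant.
\end{corollary}

\begin{proof}
If $X=\C$, then~$g$ is a polynomial, of degree~$d$ say, and B\"ottcher's theorem conjugates it near $\infty$ to $w\mapsto w^d$. By Theorem~\ref{nofactor}, $\varphi$ is bounded.

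If $X=\C^*$, then $g(w)=cw^j$ with $|j|\ge2$. After rescaling~$w$, we have $\varphi(w^{j^2})=f^2(\varphi(w))$. Applying Theorem~\ref{nofactor} to $\varphi(w)$ and to $\varphi(1/w)$, we find again that $\varphi$ is bounded.
\end{proof}

\section{Homoclinic orbits and Poincar\'e functions}\label{homoclinic}

In this section we fix a {\tef}~$f$ and an open set~$V$ that meets $J(f)$. We use the following classical fact; see \cite{wB06}. A family of holomorphic functions is normal if there are three distinct values in $\C$ that no member of the family takes with multiplicity one.

\begin{lemma}\label{choice}
There is an iterate $F=f^m$ with a repelling fixed point $p\in V$ such that the set
\[
\{z: F^k(z)=p \text{ and } (F^k)'(z)\neq0, \text{ for some } k\ge0\}
\]
is dense in $J(f)$.
\end{lemma}

\begin{proof}
Take seven repelling periodic points in~$V$ and an iterate~$F$ that fixes them all. For an open set~$U$ that meets $J(f)=J(F)$, let $B(U)$ be the set of values that no iterate of~$F$ takes with multiplicity one in~$U$. By the fact above, $B(U)$ has at most two elements.

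Choose disjoint open sets $U_1,U_2,U_3$ that meet $J(f)$. One of the seven points, $p$ say, lies outside $B(U_1)\cup B(U_2)\cup B(U_3)$. So the set in the statement contains three distinct points. For any open set~$U$ that meets $J(f)$, one of these three points lies outside $B(U)$. By the chain rule, the set in the statement meets~$U$.
\end{proof}

Put $\lambda=F'(p)$ and let $\Phi$ be the Poincar\'e function of~$F$ at~$p$. This is the entire function that satisfies
\begin{equation}\label{Poincare}
\Phi(\lambda\zeta)=F(\Phi(\zeta)),\quad \Phi(0)=p,\quad \Phi'(0)=1.
\end{equation}
It is transcendental, because~$F$ is. We define
\[
E=\Phi^{-1}(J(f)),\quad
\cZ=\{a\neq0:\Phi(a)=p,\ \Phi'(a)\neq0\},\quad
\cZ^*=\bigcup_{k\ge0}\lambda^{-k}\cZ .
\]
By \eqref{Poincare}, we have $\lambda\cZ\subset\cZ$, and both~$E$ and $\cZ^*$ are invariant under multiplication by $\lambda^{\pm1}$.

\begin{lemma}\label{unique}
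\begin{itemize}
\item[(a)] The set $\cZ^*$ is a dense subset of~$E$, and it is not contained in a finite union of lines through~$0$.
\item[(b)] If a real analytic function near~$0$ vanishes at all the points of $\cZ^*$ near~$0$, then it vanishes identically.
\end{itemize}
\end{lemma}

\begin{proof}
Clearly $\cZ^*\subset E$. Let~$D$ be a disc about~$0$ in which $\Phi$ is univalent. If $\zeta\in D\setminus\{0\}$ and $F^k$ maps $\Phi(\zeta)$ to~$p$ with non-zero derivative, then $\lambda^k\zeta\in\cZ$. By Lemma~\ref{choice}, and since $J(f)$ is perfect, such points $\zeta$ are dense in $E\cap D$. By invariance, $\cZ^*$ is dense in~$E$. The rest of part~(a) follows from Lemma~\ref{lines}.

Suppose that $h\not\equiv0$ vanishes on $\cZ^*$ near~$0$. Let $h_j$ be the first non-zero homogeneous polynomial in its Taylor series, of degree~$j$. Let $k\to\infty$ through a sequence along which $(\lambda/|\lambda|)^k\to1$. For every $b\in\cZ^*$ we obtain
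\[
0=|\lambda|^{jk}h(\lambda^{-k}b)\to h_j(b).
\]
Since $h_j$ vanishes on only finitely many lines through~$0$, this contradicts part~(a).
\end{proof}

For each $a\in\cZ$ there is a unique function $\beta_a$, holomorphic near~$0$, such that
\begin{equation}\label{beta}
\Phi\circ\beta_a=\Phi\quad\text{and}\quad\beta_a(0)=a.
\end{equation}
It satisfies $\beta_a'(0)=1/\Phi'(a)$. The next lemma is, in substance, contained in \cite{BGHR}; we deduce it from Corollary~\ref{nofactor2}.

\begin{lemma}\label{nonaffine}
For every $a\in\cZ$, the function $\beta_a'$ is non-constant.
\end{lemma}

\begin{proof}
Suppose that $\beta_a(\zeta)=\alpha\zeta+a$. By \eqref{Poincare}, $\Phi$ is also invariant under the map
\[
\zeta\mapsto\lambda\beta_a(\zeta/\lambda)=\alpha\zeta+\lambda a,
\]
so $(\lambda-1)a\neq0$ is a period of $\Phi$. The periods of $\Phi$ therefore form a group $c\Z$, where $c\ne0$. By \eqref{Poincare}, $\lambda c$ is a period, so $\lambda$ is an integer.

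We can now write $\Phi(\zeta)=\varphi(e^{2\pi i\zeta/c})$, where $\varphi$ is holomorphic and non-constant in $\C^*$. Then $\varphi(w^\lambda)=F(\varphi(w))$, which contradicts Corollary~\ref{nofactor2}.
\end{proof}

The functions $\beta_a$ can be composed as follows. Let $a,b\in\cZ$ and $k\ge0$, and suppose that $\lambda^{-k}b$ lies in a disc about~$0$ in which $\beta_a$ is defined and non-zero. By \eqref{Poincare} and \eqref{beta}, the function $\zeta\mapsto\lambda^k\beta_a(\lambda^{-k}\beta_b(\zeta))$ leaves $\Phi$ invariant. Hence
\begin{equation}\label{compose}
c=\lambda^k\beta_a(\lambda^{-k}b)\in\cZ
\quad\text{and}\quad
\beta_c'(0)=\beta_a'(\lambda^{-k}b)\,\beta_b'(0).
\end{equation}

They also give rise to periodic points. For small $x\in\C$, the equation $\zeta=x\beta_a(\zeta)$ has a unique small solution
\[
\zeta_a(x)=ax+O(x^2),
\]
and this depends holomorphically on~$x$.

\begin{lemma}\label{cycles}
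Let $a\in\cZ$. For all large~$n$, the point $z_n=\Phi(\zeta_a(\lambda^{-n}))$ lies in~$V$ and is a repelling periodic point of~$f$, of least period $mn$. Its multiplier is
\begin{equation}\label{mult}
\frac{\lambda^n}{\beta_a'(\zeta_a(\lambda^{-n}))}=\lambda^n\Phi'(a)(1+o(1)).
\end{equation}
\end{lemma}

\begin{proof}
Put $\zeta_n=\zeta_a(\lambda^{-n})$. By \eqref{Poincare} and \eqref{beta}, we have
\[
F^n\bigl(\Phi(\lambda^{-n}\beta_a(\zeta))\bigr)=\Phi(\zeta),\quad\text{for $\zeta$ near } 0 .
\]
Taking $\zeta=\zeta_n$ gives $F^n(z_n)=z_n$. Differentiating at $\zeta_n$ shows that $(F^n)'(z_n)$ is given by \eqref{mult}. Also $z_n\to p\in V$.

Suppose that the least period of $z_n$ is at most $mn/2$ for infinitely many~$n$. We have $\lambda^l\zeta_n\to0$ uniformly for $0\le l\le n/2$, so for these~$n$ the whole orbit of $z_n$ lies within distance $o(1)$ of the cycle of~$p$. However, for each fixed~$k$,
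\[
F^{n-k}(z_n)=\Phi(\lambda^{n-k}\zeta_n)\to\Phi(\lambda^{-k}a),
\]
and this limit is not in the cycle of~$p$ when~$k$ is large. This contradiction shows that the least period is $mn$.
\end{proof}

\section{Proofs of Theorems~\ref{dense} and~\ref{integer}}\label{proofs1}

We keep the notation of Section~\ref{homoclinic}.

\begin{proof}[Proof of Theorem~\ref{dense}]
The group $T=\C^*/\lambda^{\Z}$ is compact. Let~$S$ be the closure in~$T$ of the set $\{\beta_a'(0):a\in\cZ\}$. Letting $k\to\infty$ in \eqref{compose}, we see that~$S$ is closed under multiplication. A non-empty closed subsemigroup of a compact group is a subgroup, so~$S$ is a closed subgroup of~$T$.

We claim that $S=T$. If not, then some non-trivial continuous character $\chi$ of~$T$ is equal to~1 on~$S$. Regarded as a character of $\C^*$, it has the form
\[
\chi(e^w)=\exp(i\re(\kappa w)),\quad\text{where }\kappa\in\C\setminus\{0\}.
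\]
Fix $a\in\cZ$. By \eqref{compose}, we have $\chi(\beta_a'(\zeta))=1=\chi(\beta_a'(0))$ for all $\zeta\in\cZ^*$ near~$0$. Thus the harmonic function
\[
h(\zeta)=\re\left(\kappa\log\frac{\beta_a'(\zeta)}{\beta_a'(0)}\right),\quad h(0)=0,
\]
takes values in $2\pi\Z$ at these points, and so vanishes on $\cZ^*$ near~$0$. By Lemma~\ref{unique}\,(b), $h\equiv0$. Hence $\beta_a'$ is constant, contrary to Lemma~\ref{nonaffine}. This proves the claim.

Since $\Phi'(a)=1/\beta_a'(0)$, the numbers $\Phi'(a)$, $a\in\cZ$, are dense in~$T$. By compactness, there is a finite set $A\subset\cZ$ with the following property: for each $\mu\in\C^*$ there exist $a\in A$ and $n\in\Z$ such that
\[
|\lambda^n\Phi'(a)/\mu-1|<\eps/2.
\]
We may assume that $\eps<1$, and then $n\to\infty$ as $|\mu|\to\infty$. The theorem now follows from Lemma~\ref{cycles}.
\end{proof}

For Theorem~\ref{integer} we need an elementary lemma.

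\begin{lemma}\label{sequence}
Let $L\ge2$ and $\ell\ge1$ be integers and let~$h$ be real analytic in an open interval~$I$ containing~$0$. If $\ell L^nh(L^{-n})\in\Z$ for all large~$n$, then~$h$ is affine in~$I$.
\end{lemma}

\begin{proof}
Otherwise $h(x)=h_0+h_1x+h_jx^j+O(x^{j+1})$, where $j\ge2$ and $h_j\neq0$. The numbers $s_n=L^nh(L^{-n})$ then satisfy
\[
s_{n+1}-Ls_n=(1-L)h_1+(L^{1-j}-L)h_jL^{(1-j)n}(1+o(1)).
\]
This sequence converges and is not eventually constant, so it cannot eventually lie in $\ell^{-1}\Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{integer}]
Suppose that every repelling periodic point in~$V$ has a multiplier of integer modulus. Then $|(F^n)'(z)|$ is an integer for every repelling fixed point $z\in V$ of $F^n$. In particular, $\lambda=Le^{i\theta}$ for some integer $L\ge2$. Fix $a\in\cZ$. We show that $|\beta_a'|$ is constant, which contradicts Lemma~\ref{nonaffine}.

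{\it Case 1: $\theta/2\pi$ is irrational.} The function
\[
h(x)=1/|\beta_a'(\zeta_a(x))|=h_0+\re(h_1x)+O(|x|^2)
\]
is real analytic near $0\in\C$. By Lemma~\ref{cycles}, $s_n=L^nh(\lambda^{-n})$ is an integer for large~$n$. We have
\[
s_{n+1}-Ls_n=\re\bigl(h_1(e^{-i\theta}-L)e^{-in\theta}\bigr)+o(1).
\]
If $h_1\neq0$, then the limit points of this sequence of integers fill an interval. So $h_1=0$ and $s_{n+1}=Ls_n$ for large~$n$. Hence $h(\lambda^{-n})=h_0$ for large~$n$.

If~$h$ were non-constant, then the first non-zero homogeneous part of $h-h_0$ would vanish at all the limit points of $(e^{-in\theta})$, that is, on the whole unit circle. So~$h$ is constant. Since $\zeta_a'(0)=a\neq0$, it follows that $|\beta_a'|$ is constant.

{\it Case 2: $\theta/2\pi$ is rational.} By Lemma~\ref{unique}\,(a), the set $\cZ$ itself is now not contained in finitely many lines through~$0$. Replacing~$F$ by an iterate changes neither $\Phi$ nor $\cZ$, so we may assume that $\lambda=L$.

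Let $b\in\cZ$. For small real~$x$ and~$y$, let $\zeta=\zeta(x,y)$ be the small solution of
\[
\zeta=x\beta_a(y\beta_b(\zeta)),
\]
and put
\[
H(x,y)=\frac1{|\beta_a'(y\beta_b(\zeta))\,\beta_b'(\zeta)|}.
\]
This function is positive and real analytic in a square $\{(x,y):|x|,|y|<\delta\}$. As in the proof of Lemma~\ref{cycles}, there exists $n_0$, with $L^{-n_0}<\delta$, such that for all $n,k\ge n_0$ the point $\Phi(\zeta(L^{-n},L^{-k}))$ is a repelling fixed point of $F^{n+k}$ in~$V$, and the modulus of the derivative of $F^{n+k}$ there is
\begin{equation}\label{twogaps}
L^{n+k}H(L^{-n},L^{-k})\in\Z .
\end{equation}

Fix $k\ge n_0$. By \eqref{twogaps} and Lemma~\ref{sequence}, there are constants $A_k$ and $B_k$ such that
\[
L^kH(x,L^{-k})=A_k+B_kx,\quad\text{for }|x|<\delta .
\]
Taking $n=n_0$ and $n=n_0+1$ in \eqref{twogaps} and subtracting, we obtain $\ell A_k\in\Z$, where $\ell=L^{n_0}(L-1)$ does not depend on~$k$. Since $A_k=L^kH(0,L^{-k})$, a second application of Lemma~\ref{sequence} shows that
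\[
H(0,y)=\frac{1}{|\beta_a'(yb)\,\beta_b'(0)|}
\]
is an affine function of~$y$.

Thus $u=1/|\beta_a'|$ is affine near~$0$ on each of the infinitely many lines $\R b$, $b\in\cZ$. Every homogeneous part of~$u$ of degree at least~2 vanishes on these lines and so is zero. Hence~$u$ is affine near~$0$. But $\log u$ is harmonic, so
\[
0=\Delta\log u=-|\nabla u|^2/u^2,
\]
and therefore $|\beta_a'|$ is constant in this case too.
\end{proof}

\section{Proofs of Theorems~\ref{marked} and~\ref{copy}}\label{proofs2}

Both proofs use the Riemann surface of a parametrised curve. This classical construction was applied to local conjugacies in \cite{BE07} and \cite{hI11}.

\begin{lemma}\label{surface}
Let~$u$ be meromorphic in $\C$ and~$v$ be entire, both non-constant. Then there exist $X\in\{\C,\C^*\}$, a holomorphic surjection $\kappa:\C\to X$, a meromorphic function $\varphi_1$ on~$X$ and a holomorphic function $\varphi_2$ on~$X$, with the following properties.
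\begin{itemize}
\item[(a)] We have $u=\varphi_1\circ\kappa$ and $v=\varphi_2\circ\kappa$. Moreover, $\kappa(\zeta)=\kappa(\zeta')$ if and only if $(u,v)$ parametrises the same germ of a curve at $\zeta$ and at $\zeta'$.
\item[(b)] Suppose that $u(\lambda\zeta)=Q(u(\zeta))$ and $v(\lambda\zeta)=f(v(\zeta))$, where $\lambda\neq0$, $Q$ is rational and~$f$ is entire. Then there is a holomorphic map $g:X\to X$ with $\kappa(\lambda\zeta)=g(\kappa(\zeta))$.
\end{itemize}
\end{lemma}

\begin{proof}
The irreducible germs of analytic curves in $\hat\C\times\C$, other than germs of coordinate lines, form a disjoint union of Riemann surfaces, with charts given by injective local parametrisations; see \cite[Chapter~I]{hW}. Let $\kappa(\zeta)$ be the germ parametrised by $(u,v)$ at $\zeta$, let $X=\kappa(\C)$, and let $\varphi_1$ and $\varphi_2$ be the coordinate projections. The surface~$X$ is a holomorphic image of $\C$, so is not hyperbolic. It carries the non-constant holomorphic function $\varphi_2$, so is not compact. Hence it is conformally equivalent to $\C$ or $\C^*$, and part~(a) follows.

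In part~(b), the germ $\kappa(\lambda\zeta)$ is the image of the germ $\kappa(\zeta)$ under the map $(Q,f)$, so~$g$ is well defined. It is holomorphic because $\kappa$ is a holomorphic surjection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{marked}]
We use the notation of Section~\ref{homoclinic} for~$f$. The point $\psi(p)$ is a fixed point of $\wt F=\wt f^{\,m}$ with multiplier $\lambda$. Let $\wt\Phi$ be the corresponding Poincar\'e function and put $\wt E=\wt\Phi^{-1}(J(\wt f))$. Define $\eta=\wt\Phi^{-1}\circ\psi\circ\Phi$ on~$E$ near~$0$. This map commutes with multiplication by $\lambda$, so it extends to a homeomorphism $\eta:E\to\wt E$ such that
\begin{equation}\label{eta}
\eta(\lambda\zeta)=\lambda\eta(\zeta)\quad\text{and}\quad\wt\Phi\circ\eta=\psi\circ\Phi .
\end{equation}
We first show that $\eta$ is linear.

Let $a\in\cZ$ and $\zeta_n=\zeta_a(\lambda^{-n})$. Then $\lambda^n\eta(\zeta_n)=\eta(\lambda^n\zeta_n)\to\eta(a)$. The multiplier of the periodic point $\psi(\Phi(\zeta_n))=\wt\Phi(\eta(\zeta_n))$ is therefore
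\[
\lambda^n\,\frac{\wt\Phi'(\lambda^n\eta(\zeta_n))}{\wt\Phi'(\eta(\zeta_n))}
=\lambda^n\bigl(\wt\Phi'(\eta(a))+o(1)\bigr).
\]
Comparing this with \eqref{mult}, we obtain $\wt\Phi'(\eta(a))=\Phi'(a)\neq0$. So there is a function $\gamma_a$, holomorphic near~$0$, with
\[
\wt\Phi\circ\gamma_a=\wt\Phi,\quad\gamma_a(0)=\eta(a),\quad\gamma_a'(0)=\beta_a'(0).
\]
By \eqref{eta}, we have $\eta\circ\beta_a=\gamma_a\circ\eta$ on~$E$ near~$0$.

Now apply \eqref{compose} to both $\Phi$ and $\wt\Phi$. Since $\gamma_c'(0)=\beta_c'(0)$ for every $c\in\cZ$, we deduce that
\begin{equation}\label{derivs}
\gamma_a'(\eta(\zeta))=\beta_a'(\zeta),\quad\text{for $\zeta\in\cZ^*$ near }0 .
\end{equation}
The function $\beta_a'$ is non-constant, by Lemma~\ref{nonaffine}, and hence so is $\gamma_a'$. Replace $\zeta$ by $\lambda^{-k}\zeta$ in \eqref{derivs}, let $k\to\infty$ and compare the first non-constant terms of the two Taylor series. They must have the same degree, $j$ say, and $(\eta(\zeta)/\zeta)^j$ must be constant on $\cZ^*$. By Lemma~\ref{unique}\,(a), it follows that $\eta(\zeta)/\zeta$ is locally constant on $E\setminus\{0\}$.

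In particular, $\eta$ is linear on~$E$ near~$a$. So $\eta=\gamma_a^{-1}\circ\eta\circ\beta_a$ agrees on~$E$ near~$0$ with a holomorphic function. This function commutes with multiplication by $\lambda$, so it is linear. By \eqref{eta}, there exists $c\neq0$ such that $\eta(\zeta)=c\zeta$ for all $\zeta\in E$.

Apply Lemma~\ref{surface} with $u=\Phi$ and $v(\zeta)=\wt\Phi(c\zeta)$. Then
\[
\varphi_1^{-1}(J(f))=\varphi_2^{-1}(J(\wt f)),
\]
and $\varphi_2=\psi\circ\varphi_1$ on this set. Suppose that $z\in J(f)$ is not a critical value of $\varphi_1$. Each point of $\varphi_1^{-1}(z)$ is then the germ of the graph of a holomorphic function that agrees with $\psi$ on $J(f)$ near~$z$. Since $J(f)$ is perfect, there is at most one such germ.

Thus $\varphi_1$ takes uncountably many values at most once. By Picard's theorem it is rational, and hence it is a M\"obius map. By symmetry, so is $\varphi_2$. Therefore $\psi$ agrees on $J(f)$ with the M\"obius map $\varphi_2\circ\varphi_1^{-1}$, apart possibly from one point and so, by continuity, everywhere. This map fixes $\infty$, because $\psi$ is a homeomorphism between unbounded closed subsets of $\C$.
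\end{proof}

\begin{proof}[Proof of Theorem~\ref{copy}]
Suppose that $\varphi$ is non-constant near~$q$. Let $\lambda$ be the multiplier of~$Q$ at~$q$ and let~$u$ be the Poincar\'e function of~$Q$ at~$q$. Then~$u$ is meromorphic in $\C$ and $u(\lambda\zeta)=Q(u(\zeta))$. The Nevanlinna characteristic of~$u$ satisfies
\[
T(|\lambda|r,u)=(\deg Q)\,T(r,u)+O(1),
\]
so~$u$ has finite order. Near~$0$, the function $v=\varphi\circ u$ satisfies $v(\lambda\zeta)=f(v(\zeta))$, and this equation extends~$v$ to a non-constant entire function. Let $X,\kappa,\varphi_1,\varphi_2$ and~$g$ be given by Lemma~\ref{surface}. Then
\begin{equation}\label{semi}
\varphi_2\circ g=f\circ\varphi_2 .
\end{equation}

We show first that~$g$ is not injective. Since $\Lambda=\{q_k:k\ge0\}$ is a homoclinic set, there exists $a\neq0$ such that $q_k=u(\lambda^{-k}a)$ for all large~$k$. In particular $u(a)=q$. Fix one such~$k$, so large that $v=\varphi\circ u$ near $\lambda^{-k}a$. For $\zeta$ near~$a$, the first~$k$ iterates of $u(\lambda^{-k}\zeta)$ under~$Q$ stay near~$\Lambda$, so
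\[
v(\zeta)=f^k\bigl(\varphi(u(\lambda^{-k}\zeta))\bigr)
=\varphi\bigl(Q^k(u(\lambda^{-k}\zeta))\bigr)=\varphi(u(\zeta)).
\]
Thus $(u,v)$ parametrises the germ at~$q$ of the graph of $\varphi$, both at~$0$ and at~$a$. Hence $\kappa(a)=\kappa(0)$. For large~$n$ we have $\kappa(\lambda^{-n}a)\neq\kappa(0)$, whereas
\[
g^n(\kappa(\lambda^{-n}a))=\kappa(a)=\kappa(0)=g^n(\kappa(0)).
\]
So~$g$ is not injective.

Next we show that~$g$ is rational. For each $x\in X$, the $x$-points of $\kappa$ are among the $\varphi_1(x)$-points of~$u$, with multiplicity, so they have finite exponent of convergence. By Borel's theorem, the entire function $\kappa$ has finite order.

Suppose that $X=\C$. By an inequality of P\'olya \cite[Section~2.7]{wH64}, there exists $c>0$ such that
\[
M(|\lambda|r,\kappa)=M(r,g\circ\kappa)\ge M\bigl(cM(r/2,\kappa),g\bigr),\quad\text{for large } r.
\]
If~$g$ were transcendental, then $\log M(|\lambda|r,\kappa)/\log M(r/2,\kappa)$ would tend to $\infty$, and $\kappa$ would have infinite order. So~$g$ is a polynomial.

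Suppose that $X=\C^*$. Then $\kappa=e^P$, where~$P$ is a non-constant polynomial. Also $g(w)=w^je^{h(w)}$, where $j\in\Z$ and~$h$ is holomorphic in $\C^*$. Hence
\[
P(\lambda\zeta)-jP(\zeta)=h(e^{P(\zeta)})+C,
\]
for some constant~$C$. The left side is a polynomial, and the right side is bounded on the unbounded set $\{\zeta:\re P(\zeta)=0\}$. So both sides are constant, and therefore~$h$ is constant.

In both cases $g:X\to X$ is a rational map of degree at least~2. By \eqref{semi} and Corollary~\ref{nofactor2}, $\varphi_2$ is constant. This is impossible, because $v=\varphi_2\circ\kappa$ is non-constant.
\end{proof}

\section{Open questions}\label{questions}

The cycles given by Theorem~\ref{dense} have long periods. On the other hand, Bergweiler, Clunie and Langley \cite{BCL} showed that, for each $n\ge2$, the periodic points of period~$n$ of a {\tef} cannot all lie on a line. This suggests the following question.

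\begin{question}
Let~$f$ be a {\tef} and let $n\ge2$. Must~$f$ have a periodic point of least period~$n$ with a non-real multiplier?
\end{question}

The answer is `no' for $n=1$, as $f(z)=z+\sin z$ shows.

Our second question concerns Theorem~\ref{copy}. Its proof uses the fact that~$Q$ is defined and single-valued on the whole sphere.

\begin{question}
Can two non-commuting contracting inverse branches of iterates of a {\tef}, which map a disc into itself, both be algebraic functions in some conformal coordinate on that disc?
\end{question}

\end{document}
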